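\documentclass[12pt]{amsart}
\usepackage{amscd,amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{nota}[thm]{Notations}
\newtheorem{chal}[thm]{Challenge}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
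\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\qf}{{\rm qf}}

\begin{document}

\title[A cycle complex for singular schemes]{A cycle complex for the motivic cohomology of singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The degenerating simplices
$$X^n=\{t_0+\cdots+t_n=f\}\subset X\times\A^{n+1}$$
form a smooth cosimplicial resolution of the hypersurface $f=0$ in a smooth affine variety $X$. Every affine scheme $Y$ of finite type over a field has a resolution of this kind. In characteristic zero, we show that algebraic cycles over the henselization of the resolution along $Y$ compute the Elmanto--Morrow motivic cohomology of $Y$, integrally and in all degrees, in every weight $j\ge\dim Y$. The bound is sharp, and the lower weights are given by a finite Bass construction on the same complexes.

The main step is an affine analogue of proper base change for motivic cohomology with finite coefficients.
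\end{abstract}
\subjclass[2020]{Primary 14C25, 14F42; Secondary 19E15}
\maketitle

\section{Introduction}

Our aim is to describe the motivic cohomology of a singular scheme by algebraic cycles on regular schemes. Consider first the plane cubic $Y:y^2=x^3+ax^2$ over a field $k$ of characteristic zero. Its Picard group is $k^\times$ for $a=1$ and $k$ for $a=0$. In both cases it is also the Picard group of the henselization of $\A^2$ along $Y$. Thus in weight one, divisors on a regular scheme detect the passage from $\G_m$ to $\G_a$. Weight zero is different. The loop on the nodal curve gives a class in $H^1(Y,\Z(0))$, and this group vanishes on smooth varieties. We shall see that the dividing line is always the dimension of $Y$.

The henselization has too many units, and one corrects this simplicially. If $Y$ is a hypersurface $f=0$ in a smooth affine variety $X$, put
\begin{equation}\label{simplex}
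X^n=\{(x,t_0,\dotsc,t_n)\in X\times\A^{n+1}\ :\ t_0+\cdots+t_n=f(x)\}.
\end{equation}
Over $X\setminus Y$ the fibres are ordinary simplices $\Delta^n$. Over $Y$ they are the degenerate simplices $Q^n$ with which Bloch and Esnault \cite{BE} defined additive Chow groups, and $Y$ sits in $X^n$ as the locus of vertices $t_0=\cdots=t_n=0$. Any affine $Y$ of finite type has a smooth cosimplicial resolution $X^\bullet$ playing the same role. Let $X^{n,h}$ be the henselization of $X^n$ along $Y$. Let $\sZ^j(Y,n)$ be the group of codimension $j$ cycles on
$$X^{n,h}\times\Delta^n\times\A^j$$
which are quasi-finite over $X^{n,h}\times\Delta^n$. The face maps make $\sZ^j(Y,\bullet)$ a complex.

Write $H^i(Y,\Z(j))$ for the motivic cohomology of Elmanto and Morrow \cite{EM}. It is constructed by trace methods, it sees nilpotent elements, and it forms the $E_2$ term of a spectral sequence converging to the non-connective $K$-theory of $Y$.

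\begin{thm}\label{thmA}
Let $Y$ be an affine scheme of finite type over a field of characteristic zero. For $j\ge\dim Y$ and all $n\in\Z$,
$$H_n(\sZ^j(Y,\bullet))\cong H^{2j-n}(Y,\Z(j)).$$
\end{thm}

There is no hypothesis on the singularities, $Y$ need not be reduced, and nothing is sheafified. The bound on $j$ cannot be improved (Remark \ref{sharp}). For $j<d=\dim Y$, we show that motivic cohomology is the homology of the complex obtained from $\sZ^d$ by applying Bass's construction $d-j$ times (Theorem \ref{main}). Taking \v Cech complexes, we get a complex of algebraic cycles computing motivic cohomology in all weights and degrees for any separated scheme of finite type.

Additive Chow groups were the first of a series of attempts to describe the $K$-theory of singular and non-reduced schemes by cycles; see for instance \cite{R}, \cite{BS}, \cite{PJ}. The $\A^1$-invariant theory, which ignores nilpotents, has descriptions by cycles through cdh hypercohomology \cite{FV} or hyperresolutions \cite{H}. The complex $\sZ^j(Y,\bullet)$ is a model for what is called lisse motivic cohomology in \cite{EM}, namely the homotopy colimit of the motivic complexes of all smooth affine varieties receiving a map from $Y$. This is Fulton's construction of a Chow ring \cite{F}, carried out on complexes. The lisse theory was known to agree with motivic cohomology for local rings in degrees $\le j$ \cite[Theorem 1.10]{EM}, rationally in degrees $\le 2j$ (Section 3), and after sheafification for the pro-cdh topology \cite{KS}. A related comparison of motivic spectra is proved in \cite{PD}. Elmanto and Morrow also treat zero-cycles on surfaces, and they leave the general relation with cycles open \cite[\S1.4]{EM}. Theorem \ref{thmA} has new consequences even for a local ring $\sO$ of a variety. It gives
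$$H^i(\sO,\Z(j))=0\qquad\text{for }i>j\ge\dim\sO,$$
whereas the vanishing theorem of \cite{EM} requires $i>j+\dim\sO$.

The difficulty lies with finite coefficients. For them we prove a motivic form of Gabber's affine analogue of proper base change \cite{G}.

\begin{thm}\label{thmB}
Let $X$ be a smooth affine variety over a field of characteristic zero, $Y\subset X$ any closed subscheme, and $X^h_Y$ the henselization of $X$ along $Y$. For $j\ge\dim Y$, $\ell\ge1$ and all $i$,
$$H^i(X^h_Y,\Z/\ell(j))\cong H^i(Y,\Z/\ell(j)).$$
\end{thm}

The dimension of $X$ plays no role. For smooth $Y$ the statement holds in all weights, by Druzhinin \cite{D}. Levine's tubular neighbourhoods \cite{L} give related results for smooth and normal crossing subschemes. For singular $Y$ the right side is a cdh cohomology group, and the content of the theorem is that \'etale neighbourhoods suffice to compute it.

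The proof is by induction on $\dim Y$. A class on $X$ relative to $Y$ is first killed on an \'etale neighbourhood of a smaller subscheme containing the singular locus. This uses the induction hypothesis and Poincar\'e duality on a resolution of $Y$ (Section 5). We then translate the cycles representing the class, so that its support meets $Y\times\Delta^n$ in a set quasi-finite over $\Delta^n$. Cohomology with such supports satisfies excision, and this lets us combine the vanishing near the singular locus with a contraction near the smooth locus (Section 6).

\section{The cycle complex}

Throughout, $k$ is a field of characteristic zero and $j\ge0$.

\begin{nota}\label{nota}
Complexes are viewed in the derived $\infty$-category, and $\fib$ denotes the homotopy fibre. We write $|C_\bullet|$ for the direct sum total complex of a simplicial object in complexes. For a presheaf of complexes $F$ we put $C_*F(T)=|F(T\times\Delta^\bullet)|$. If $F$ is $\A^1$-invariant, then $F\simeq C_*F$. Maps of presheaves which are $\A^1$-homotopic become homotopic after applying $C_*$ \cite[Lemma 2.18]{MVW}. Presheaves on smooth affine schemes are extended to cofiltered limits of such schemes by taking colimits.

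Let $\Z(j)(Y)$ be the motivic complex of \cite{EM}. We use the following properties, for quasi-compact separated $\Q$-schemes \cite[Theorems 1.1, 1.4, 1.14, 4.13]{EM}.
\begin{itemize}
\item[(M1)] $\Z(j)$ is a Nisnevich sheaf commuting with filtered colimits of rings. It satisfies the projective bundle formula. On smooth varieties over a field it is Voevodsky's motivic complex.
\item[(M2)] There is a natural splitting $K(Y)_\Q\simeq\bigoplus_j\Q(j)(Y)[2j]$, at least for $Y$ noetherian of finite dimension.
\item[(M3)] $\Z(j)/\ell$ is cdh motivic cohomology with coefficients in $\Z/\ell$. In particular it is an $\A^1$-invariant cdh sheaf.
\item[(M4)] For $Y$ noetherian, $H^i(Y,\Z(j))=0$ if $i>j+\dim Y$.
\end{itemize}

For $T$ smooth, let $L^j(T)$ be the free abelian group on the integral closed subschemes of $T\times\A^j$ which are quasi-finite over $T$ and dominate a component of $T$. This is the presheaf $z_{equi}(\A^j,0)$. By Friedlander and Voevodsky \cite[Theorems 7.4 and 8.1]{FV}, together with \cite[Theorem 16.7]{MVW}, there is a natural equivalence
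\begin{equation}\label{FV}
C_*L^j(T)\simeq\Z(j)(T)[2j]\qquad\text{for $T$ smooth and quasi-projective.}
\end{equation}
\end{nota}

\begin{defn}
Let $Y=\Spec R$ be of finite type over $k$. A \emph{smooth resolution} of $Y$ is a cosimplicial scheme $X^\bullet=\Spec R_\bullet$, where $R_\bullet\to R$ is a simplicial resolution and each $R_n$ is a polynomial ring over a smooth $k$-algebra. Let $X^{n,h}=\Spec R^h_n$ be the henselization of $X^n$ along $Y$. We set
$$\sZ^j(Y,n)=L^j(X^{n,h}\times\Delta^n).$$
The boundary is the alternating sum of the pullbacks along the faces of the cosimplicial scheme $X^{\bullet,h}\times\Delta^\bullet$.
\end{defn}

By \eqref{FV} and the Eilenberg--Zilber theorem, $\sZ^j(Y,\bullet)$ is equivalent to $|\Z(j)(X^{\bullet,h})|[2j]$. Restriction to $Y$ therefore gives a cycle map
\begin{equation}\label{cl}
\cl:\sZ^j(Y,\bullet)\longrightarrow\Z(j)(Y)[2j].
\end{equation}

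\begin{rmks}\label{rmks}
\begin{itemize}
\item[(i)] If $Y\subset X$ is defined by a regular sequence $f=(f_1,\dotsc,f_c)$, then \eqref{simplex}, with $t_i\in\A^c$, is a smooth resolution. Indeed it is the bar construction computing $\sO(X)\otimes^L_{\sO(\A^c)}k$.
\item[(ii)] Since $R$ is noetherian, one can always take the $X^n$ to be affine spaces of finite dimension. One can also take the standard resolution $R_0=k[R]$, $R_{n+1}=k[R_n]$. With the latter choice $\sZ^j(Y,\bullet)$ is strictly functorial in $Y$.
\item[(iii)] For $S$ smooth and affine, we use $X^\bullet\times S$ as the resolution of $Y\times S$. For a contravariant functor $G$ to complexes, Bass's construction $\beta G(Y)$ is the total complex of
$$G(Y)\to G(Y\times U_0)\oplus G(Y\times U_\infty)\to G(Y\times\G_m),$$
where $U_0,U_\infty$ are the standard charts of $\P^1$ and the middle term is in degree zero. It applies to $\sZ^j$ and can be iterated. If $G$ is a Zariski sheaf, $\beta G(Y)$ is the cone of $G(Y)\to G(Y\times\P^1)$. So (M1) gives
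\begin{equation}\label{bass}
\beta^r\big(\Z(j+r)[2j+2r]\big)\simeq\Z(j)[2j].
\end{equation}
\end{itemize}
\end{rmks}

The next lemma is the usual computation of a left Kan extension from smooth algebras; compare \cite[Appendix A]{EHKSY}.

\begin{lem}\label{lke}
There is a natural equivalence
$$\sZ^j(Y,\bullet)\simeq\hocolim_{Y\to T}\ \Z(j)(T)[2j],$$
where $T$ runs over smooth affine $k$-schemes. In particular the left side does not depend on the resolution.
\end{lem}
\begin{proof}
Put $R_{-1}=M_0=R$, and for $n\ge1$ let
$$M_n=\ker\Big(\prod_{0\le a\le n}R_{n-1}\to\prod_{0\le a<b\le n}R_{n-2}\Big)$$
be the matching ring. As $R_\bullet$ is a resolution, $R_n\to M_n$ is onto. Each factor above is a quotient of $R_n$ through the corresponding face maps. Henselization is flat and commutes with passing to quotients. Hence $M_n^h=M_n\otimes_{R_n}R_n^h$ is the matching ring of $R^h_\bullet$, and $R_n^h\to M_n^h$ is onto. Its kernel lies in the kernel of $R_n^h\to R$, so it is a henselian ideal.

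For $T$ smooth and affine, $T(R_n^h)\to T(M_n^h)$ is therefore onto \cite{E}. This says that $T(R^h_\bullet)\to T(R)$ is a trivial Kan fibration. Thus the natural map $|F(X^{\bullet,h})|\to\hocolim_{Y\to T}F(T)$ is an equivalence when $F$ is the free abelian presheaf on a smooth affine scheme. Both sides commute with shifts and colimits in $F$, so it is an equivalence for all $F$.
\end{proof}

\section{Cycles and rational $K$-theory}

With rational coefficients the comparison follows from $K$-theory; compare \cite[\S2.1]{Bo}.

\begin{prop}\label{rational}
Let $Y$ be affine of finite type with $\dim Y\le j$, and let $S=\A^a\times\G_m^b$. Then the cycle map \eqref{cl} for $Y\times S$ is an equivalence after tensoring with $\Q$.
\end{prop}
\begin{proof}
By a theorem of Bhatt and Lurie, connective $K$-theory of $k$-algebras is left Kan extended from smooth $k$-algebras \cite[Appendix A]{EHKSY}. By Lemma \ref{lke} and (M2), the direct sum over all weights of the maps $\cl\otimes\Q$ is the map from connective to non-connective rational $K$-theory. So $\cl\otimes\Q$ identifies its source with $(\tau^{\le2j}\Q(j)(Y\times S))[2j]$. It remains to show that $H^i(Y\times S,\Z(j))=0$ for $i>2j$.

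Let $T$ be an affine $k$-scheme and $U'\subset U\subset\A^1_k$ non-empty open sets. A class on $T\times U$ which dies on $T\times U'$ comes from cohomology with supports in $T\times(U\setminus U')$. By excision it extends to a class on $T\times\P^1$ vanishing on $T\times\{\infty\}$. By the projective bundle formula the extension is a multiple of $c_1(\sO(1))$, so it vanishes on $T\times U$. Thus restriction from $T\times U$ to $T_{k(t)}$ is injective. Repeating this over successive function fields, we embed $H^i(Y\times S,\Z(j))$ in $H^i(Y_{k(S)},\Z(j))$. By (M4) the last group is zero for $i>j+\dim Y$.
\end{proof}

\section{Henselian tubes}

\begin{nota}
Fix $\ell\ge1$ and put $\Lambda=\Z/\ell$. We write $E^j=\Z(j)/\ell$, or simply $E$. If $Y\subset X$ is closed and $V$ is an $X$-scheme, we put
$$E(V,Y)=\fib\big(E(V)\to E(V\times_XY)\big).$$
For a closed subset $W\subset V$, always assumed to have quasi-compact complement, we put $E_W(V,Y)=\fib(E(V,Y)\to E(V\setminus W,Y))$.

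For a noetherian $\Q$-scheme $X$ of finite dimension, let $DM(X)$ be the category $DM_{cdh}(X,\Lambda)$ of Cisinski and D\'eglise \cite{CD1}. It has the six operations, it is continuous, and it represents $E$. There is an \'etale realization to $D(X_{\text{\'et}},\Lambda)$ commuting with $f^*$, $f_!$ and, for smooth $f$, with $f_\sharp$ \cite{CD2}. An object $\sM$ of $DM(X)$ has a complex of sections $\sM(V)$ over any smooth $X$-scheme $V$, functorial for finite correspondences over $X$. For $X'\to X$ separated of finite type, $V\mapsto E(X'\times_XV,Y)$ is of this form.

Now let $X$ be smooth and affine. An \emph{\'etale neighbourhood} of a closed subscheme $Y$ is an affine \'etale $V\to X$ with $V\times_XY=Y$. For affine $S$, the \emph{tube} $X^h_Y(S)$ is the henselization of $X\times S$ along $Y\times S$. For $S=\Spec k$ we write $X^h_Y$.
\end{nota}

Tubes are functorial for finite correspondences between smooth affine schemes. Let $\Gamma\subset S'\times S$ be an elementary correspondence. The scheme $X^h_Y(S')\times_{S'}\Gamma$ is finite over $X^h_Y(S')$, so it is henselian along $Y\times\Gamma$. Its map to $X\times S$ therefore lifts uniquely to $X^h_Y(S)$. This gives a finite correspondence from $X_Y^h(S')$ to $X^h_Y(S)$ over $X$, and uniqueness of the lifts gives compatibility with composition. Hence $S\mapsto\sM(X^h_Y(S))$ is a complex of presheaves with transfers.

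The following is a variant of Suslin's rigidity argument \cite{SV}.

\begin{lem}\label{hi}
For $\sM\in DM(X)$, the presheaf $S\mapsto\sM(X^h_Y(S))$ on smooth affine $k$-schemes is $\A^1$-invariant.
\end{lem}
\begin{proof}
Replacing $(X,Y)$ by $(X\times S,Y\times S)$, we have to compare $X^h_Y$ with $B=X^h_Y(\A^1)$. The map $B\to X^h_Y$ has a zero section, so it suffices to show that every class on $B$ comes from $X^h_Y$. Such a class is defined on an \'etale neighbourhood $V$ of $B_0=Y\times\A^1$ in $X\times\A^1$. There are two $X$-morphisms $B\to V$, the canonical one and the composite $B\to X^h_Y\to B\to V$. They give sections $s_1,s_0$ of the smooth affine curve
$$f:C=V\times_XB\to B.$$
It is enough to prove that $s_0$ and $s_1$ define the same element of $\Hom_{DM(B)}(\Lambda,f_\sharp\Lambda)$.

Choose a compactification $\bar C\to B$ with boundary $\partial$. Since $f_\sharp\Lambda=f_!\Lambda(1)[2]$, this group is $H^2(\bar C,\partial;\Lambda(1))$. The cone of $\Lambda(1)\to R\Gamma_{\text{\'et}}(-,\mu_\ell)$ is a cdh sheaf. By Kummer theory its stalks lie in degrees $\ge2$. So its value on any scheme, and hence on any pair, lies in degrees $\ge2$. It follows that the realization
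$$\Hom_{DM(B)}(\Lambda,f_\sharp\Lambda)\longrightarrow H^0_{\text{\'et}}(B,Rf_!\mu_\ell[2])$$
is injective.

Gabber's theorem \cite{G} says that an affine henselian pair has the same \'etale cohomology as its closed subscheme, for any torsion coefficients. So we may compute the right side on $B_0$. Over $B_0$ the curve $C$ is the affine line, and all its sections have the same class.
\end{proof}

By local uniformization, valuation rings containing $k$ are filtered colimits of smooth $k$-algebras. So our presheaves can be evaluated on them.

\begin{lem}\label{acyclic}
Let $F$ be a complex of presheaves with transfers on smooth affine $k$-schemes. If $F(O)$ is acyclic for every henselian valuation ring $O\supset k$ of finite rank, then $C_*F(k)$ is acyclic.
\end{lem}
\begin{proof}
By the spectral sequence of the filtration by skeleta, we may assume that $F$ is a single presheaf. Extend it to all smooth schemes by right Kan extension in the category of finite correspondences. This does not change its values on affine schemes. Henselian valuation rings form a conservative family of points for the cdh topology \cite{GK}, and each is a filtered union of henselian valuation rings of finite rank. Hence $F_{cdh}=0$. By \cite[Theorem 5.5]{FV}, $C_*F$ is then acyclic locally for the Zariski topology, and in particular on $\Spec k$.
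\end{proof}

\section{Duality}

In this section we treat schemes whose whole dimension is at most the weight. For these, duality moves relative classes away from the closed subscheme.

Let $P$ be smooth and projective of pure dimension $N$. Let $A$ and $B$ be reduced divisors without common components, such that $A+B$ has strict normal crossings. Put $T=P\setminus B$ and
$$\Theta(S)=E^N(T\times S,A),\qquad\Theta^{\rm fin}(S)=\colim_WE^N_{W\cap(T\times S)}(T\times S,A),$$
where $W$ runs over the closed subsets of $(P\setminus A)\times S$ which are finite over $S$.

\begin{lem}\label{duality}
The map $C_*\Theta^{\rm fin}(k)\to C_*\Theta(k)\simeq E^N(T,A)$ is an equivalence.
\end{lem}
\begin{proof}
Write $B=B_1\cup\cdots\cup B_r$ with $B_i$ smooth, not necessarily connected. We use induction on $r$, for all $N$ at once.

Let $r=0$ and $U=P\setminus A$. For $S$ connected, $H^i_W(P\times S,\Lambda(N))$ is the higher Chow group $CH_{\dim S}(W,2N-i;\Lambda)$. Since $\dim W\le\dim S$, it vanishes for $i\ne2N$, and for $i=2N$ it is free on the components of $W$ which dominate $S$. Thus $\Theta^{\rm fin}[2N]\simeq\Lambda_{tr}(U)$, with the identity of $U$ corresponding to the class of the diagonal. On the other hand $\Theta[2N]$ is the motive $\underline{\Hom}(M^c(U),\Lambda(N)[2N])$. The map defined by the diagonal is the Poincar\'e duality isomorphism of $M(U)$ with this motive \cite[Theorem 4.3.7]{V}. Taking sections over $k$ gives the claim.

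Let $r>0$ and $B'=B_1\cup\cdots\cup B_{r-1}$. The divisor $B_r$ is transversal to all intersections of components of $A$. Apply purity to $P$ and to these intersections, and use descent for the closed covering of $A$. We find that the Gysin map for $B_r$ is an equivalence for cohomology relative to $A$, with any supports. Localization then gives a fibre sequence
$$\Theta_{(B_r,\,A\cap B_r,\,B'\cap B_r)}[-2]\longrightarrow\Theta_{(P,A,B')}\longrightarrow\Theta_{(P,A,B)}$$
and a compatible one for $\Theta^{\rm fin}$. The induction hypothesis applies to the first two terms.
\end{proof}

\begin{prop}\label{proper}
Let $X$ be smooth and affine, $Z\subset X$ closed, and $X'\to X$ a projective morphism with $\dim X'\le j$. Then $E(X'\times_XX^h_Z,Z)=0$.
\end{prop}
\begin{proof}
We use induction on $\dim X'$. The complex in question satisfies descent for abstract blow-ups of $X'$. By resolution of singularities we may therefore assume that $X'$ is smooth and connected, and that the reduced preimage $Z'$ of $Z$ is either $X'$ or a strict normal crossing divisor. The first case is trivial.

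In the second case, a given class is defined over an \'etale neighbourhood of $Z$. Replacing $X$ by this neighbourhood, we may assume that it comes from a class $x$ in $E(X',Z')$. Put $T=X'\times\A^c$, where $c=j-\dim X'$. By resolution we can write $T=P\setminus B$ as above, with $N=j$ and with $A$ the closure of $Z'\times\A^c$. By homotopy invariance $E(T,A)=E(X',Z')$. So by Lemma \ref{duality}, $x$ lifts to $C_*\Theta^{\rm fin}(k)$.

Put $F(S)=E(X'\times_XX^h_Z(S),Z)$. Restriction to $X'\times\{0\}$ and then to the tube defines a map $\Theta\to F$. Let $W$ be one of the supports occurring in $\Theta^{\rm fin}(S)$. Its intersection with $X'\times\{0\}\times S$ has closed image in $X\times S$, and this image misses $Z\times S$. So its preimage in $X^h_Z(S)$ is empty. Hence the composite $\Theta^{\rm fin}\to F$ is zero, and $x$ dies in $C_*F(k)$. Finally $C_*F(k)\simeq F(k)$ by Lemma \ref{hi}.
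\end{proof}

\section{Quasi-finite supports}

Let $(T,T_0)$ be an affine henselian pair over $k$. All closed subsets, including $T_0$, are assumed to be defined by finitely many equations. For $F\subset T_0$ closed, put
$$\sE(T,F)=\colim_{W\cap T_0\subset F}E_W(T,T_0),$$
where $W$ runs over closed subsets of $T$. The henselization $T^h_F$ of $T$ along $F$ is also henselian along the preimage of $T_0$, so $\sE(T^h_F,F)$ is defined.

\begin{lem}\label{excision}
\begin{itemize}
\item[(i)] $\sE(T,F\sqcup F')\simeq\sE(T,F)\oplus\sE(T,F')$.
\item[(ii)] $\sE(T,F)\to\sE(T^h_F,F)$ is an equivalence.
\end{itemize}
\end{lem}
\begin{proof}
Every closed $W\subset T$ is henselian along $W\cap T_0$. So a decomposition of $W\cap T_0$ into disjoint closed sets lifts uniquely to $W$. This gives (i).

If $W\cap T_0\subset F$, the same observation shows that $T^h_F\to T$ is an isomorphism over $W$. By Nisnevich excision and continuity, it induces an equivalence on $E_W$. It remains to show that every support occurring in $\sE(T^h_F,F)$ is the preimage of such a $W$.

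Such a support comes from a closed subscheme $W_1$ of an \'etale neighbourhood of $F$ in $T$, with $W_1\times_TT_0$ supported in $F$. The map $W_1\times_TT_0\to T_0$ is unramified, and it is a closed immersion on reduced schemes. So it is a closed immersion. By Zariski's main theorem $W_1$ is open in a finite $T$-scheme $\overline W_1$. The subscheme $W_1\times_TT_0$ is open and closed in $\overline W_1\times_TT_0$, so it lifts to an open and closed subscheme $W\subset\overline W_1$. All closed points of $W$ lie over $T_0$, hence $W\subset W_1$. Thus $W_1=W\sqcup W'$, where $W'$ has empty preimage in $T^h_F$. By Nakayama's lemma, the finite map $W\to T$ is a closed immersion. The given support is contained in $W\times_TT^h_F$, and both map isomorphically to $W$. So they are equal.
\end{proof}

Let $X$ be smooth and affine, and $Y\subset X$ closed and reduced. Put
$$D_X(S)=\colim_F\ \sE(X^h_Y(S),F),$$
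where $F$ runs over the closed subsets of $Y\times S$ which are quasi-finite over $S$. This condition on supports is preserved by finite correspondences, so $D_X$ is a complex of presheaves with transfers.

\begin{prop}\label{local}
Let $g\in\sO(X)$ be such that $U=Y\setminus\{g=0\}$ is smooth, and put $Z=Y\cap\{g=0\}$. Let $X_1$ be an \'etale neighbourhood of $Z$ in $X$, and define $D_{X_1}$ using $Y_1=Y\times_XX_1$. Then
$$C_*D_X(k)\longrightarrow C_*D_{X_1}(k)$$
is an equivalence.
\end{prop}
\begin{proof}
Define $D^\circ_X$ like $D_X$, using only those $F$ which are contained in $U\times S$. Let $\bar D_X$ be the cone of $D_X^\circ\to D_X$. We show that $C_*D^\circ_X=0$, which then also holds for $X_1$, and that $C_*\bar D_X(k)\simeq C_*\bar D_{X_1}(k)$.

The first point is a contraction onto the smooth part, as in \cite{L}. Let $N$ be the normal bundle of $U$ in $X[1/g]$. Since $U$ is smooth and affine, some \'etale neighbourhood of $U$ in $X[1/g]$ retracts onto $U$ \cite{E}. If $I$ is the ideal of $U$ there, an $\sO(U)$-linear splitting of $I\to I/I^2$ gives a map to $N$ which is \'etale along $U$. So the tubes of $U$ in $X[1/g]$ and in $N$ are isomorphic. By Lemma \ref{excision}(ii),
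$$D^\circ_X(S)\simeq\colim_F\ \sE(N^h_U(S),F),$$
with $F$ closed in $Y\times S$, contained in $U\times S$ and quasi-finite over $S$. Scalar multiplication in $N$ gives maps of pairs $N_U^h(S\times\A^1)\to N^h_U(S)$. They carry the term indexed by $F$ to the term indexed by $F\times\A^1$. We get a natural map $D^\circ_X(S)\to D^\circ_X(S\times\A^1)$. At $1\in\A^1$ it is the identity. At $0$ it factors through the cohomology of $U\times S$ relative to itself, which is zero. Hence $C_*D^\circ_X=0$.

For the second point, by Lemma \ref{acyclic} it suffices to prove that $\bar D_X(O)\simeq\bar D_{X_1}(O)$ for $O$ a henselian valuation ring of finite rank. The space $Y_O$ is noetherian, and the closed sets $F\subset Y_O$ quasi-finite over $O$ are the finite closed sets. Each of them is a disjoint union of henselian local schemes. Indeed, $F$ is the disjoint union of a finite $O$-scheme and a scheme over the punctured spectrum of $O$, and the punctured spectrum is empty or the spectrum of a henselian valuation ring of smaller rank. By Lemma \ref{excision}(i),
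$$D_X(O)=\bigoplus_{w\in Y_O}\sE_w,\qquad\bar D_X(O)=\bigoplus_{w\in Z_O}\sE_w.$$
Here $w$ runs over closed points, and $\sE_w$ is the colimit of $\sE(X^h_Y(O),F)$ over the connected finite closed sets $F$ containing $w$.

Fix a closed point $w\in Z_O$. We also view it as a closed point of $Y_{1,O}$. Any $F$ as above is henselian local with closed point $w$. So its preimage in $Y_{1,O}$ is $\tilde F\sqcup F'$, where $\tilde F\cong F$ and $F'$ misses $Z_O$. The henselizations of $X_O$ along $F$ and of $X_{1,O}$ along $\tilde F$ agree. By Lemma \ref{excision}(ii), the terms indexed by $F$ and $\tilde F$ agree.

It remains to see that the sets $\tilde F$ are cofinal. Let $F_1\subset Y_{1,O}$ be a connected finite closed set containing $w$, and let $F$ be the closure of its image in $Y_O$. An integral scheme of finite type dominating a valuation ring, with generic fibre of dimension zero, is quasi-finite over it (EGA IV, 14.3.10). Applying this to the quotients of $O$ by prime ideals, we see that $F$ is finite. It is connected and contains $w$. Since $F_1$ is connected, $F_1\subset\tilde F$.
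\end{proof}

The weight played no role in Proposition \ref{local}. It enters when we move classes so that they have quasi-finite supports. The next lemma is in the spirit of Suslin's equidimensionality theorem \cite{S}.

\begin{lem}\label{generic}
Let $S$ be of finite type over $k$, and let $\Gamma\subset X\times S\times\A^j$ be a constructible set whose fibres over $S$ have dimension $\le j$. There is a morphism $\pi:X\to\A^j$ such that
$$\Gamma_\pi=\{(x,s):(x,s,\pi(x))\in\Gamma\}$$
has finite fibres over $S$.
\end{lem}
\begin{proof}
Fix $m>\dim S$. Embed $X$ in an affine space, and let $H$ be the space of maps to $\A^j$ given by polynomials of degree $\le m$. Evaluation at any $m$ distinct geometric points maps $H$ onto $(\A^j)^m$. Consider the constructible set
$$I=\{(\pi,s,x_1,\dotsc,x_m):\ x_i\text{ distinct},\ (x_i,s)\in\Gamma_\pi\}.$$
It maps to the $m$-fold fibre product of $\Gamma$ over $S$, which has dimension at most $\dim S+mj$. The non-empty fibres have dimension $\dim H-mj$. Hence $\dim I\le\dim H+\dim S$.

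If $\Gamma_\pi$ has an infinite fibre, then the fibre of $I$ over $\pi$ has dimension at least $m$. Such $\pi$ lie in a constructible set of dimension at most $\dim H+\dim S-m<\dim H$. As $k$ is infinite, $H$ has a $k$-point outside this set.
\end{proof}

For an affine \'etale map $X_1\to X$, put
$$G(S)=\fib\big(E(X\times S,Y)\to E(X_1\times S,Y)\big).$$
Call a closed subset $W$ of $X\times S$ or of $X_1\times S$ \emph{admissible} if $W\times_XY$ is quasi-finite over $S$. Define $G^\qf(S)$ like $G(S)$, replacing each of the two terms by the colimit of the complexes with admissible supports.

\begin{prop}\label{moving}
If $\dim Y\le j$, then $C_*G^\qf(k)\to C_*G(k)\simeq G(k)$ is surjective on cohomology.
\end{prop}
\begin{proof}
Put $L=L^j\otimes\Lambda$. The \emph{zero locus} of a generator $\alpha\subset T\times\A^j$ of $L(T)$ is the closed set $\alpha\cap(T\times\{0\})$ of $T$. Let $L_0\subset L$ be spanned by the generators with empty zero locus. For such an $\alpha$, the set
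$$\{(t,\lambda,z):(t,\lambda z)\in\alpha\}$$
is a generator of $L_0(T\times\A^1)$. It equals $\alpha$ for $\lambda=1$ and is empty for $\lambda=0$. Thus $C_*L_0$ is acyclic. Putting $\bar L=L/L_0$, we get from \eqref{FV}
$$C_*L\simeq C_*\bar L\simeq E[2j]$$
on smooth quasi-projective schemes. In $\bar L$, a generator restricts to zero on the complement of its zero locus.

Choose a cubical hyperresolution of $Y$ \cite{GNPP}. It has finitely many terms, which are smooth, projective over $Y$, and of dimension at most $\dim Y$, and it computes cdh cohomology. Together with its map to $X$ it gives a bounded complex $K$ of schemes smooth over $k$ and projective over $X$, such that $E(V,Y)=\Tot E(K\times_XV)$ for $V$ smooth over $X$. For a presheaf $F$ put
$$F_K(S)=\fib\big(\Tot F(K\times S)\to\Tot F(K\times_XX_1\times S)\big).$$
Then $G[2j]\simeq(C_*\bar L)_K$, and the maps $L_K\to\bar L_K\to G[2j]$ become equivalences after applying $C_*$. Let $\bar L^\qf_K(S)\subset\bar L_K(S)$ be the subcomplex of sections whose components restrict to zero over the complement of an admissible set. The map $\bar L_K^\qf\to G[2j]$ factors canonically through $G^\qf[2j]$. So it is enough to show that every homology class of $C_*L_K(k)$ has a representative mapping into $C_*\bar L^\qf_K(k)$.

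Let $\xi$ be a representative. It involves finitely many generators $\alpha\subset T\times\Delta^n\times\A^j$, where $T$ is a term of $K$ or of $K\times_XX_1$. Let $\Gamma_\alpha$ be the image of $\alpha\times_XY$ in $X\times\Delta^n\times\A^j$. Since $\alpha$ is quasi-finite over $T\times\Delta^n$, the fibres of $\Gamma_\alpha$ over $\Delta^n$ have dimension at most
$$\dim(T\times_XY)\le\dim Y\le j.$$
Apply Lemma \ref{generic} to the disjoint union of the $\Gamma_\alpha$, to get $\pi:X\to\A^j$.

Translation by $-\pi$ on $\A^j$ is an automorphism of $L(T)$, natural for $X$-morphisms of $T$. Translation by $-\lambda\pi$, $\lambda\in\A^1$, is a natural homotopy from it to the identity. So the translate of $\xi$ is homologous to $\xi$. The zero locus of the translate of $\alpha$ has closed image in $X\times\Delta^n$, respectively $X_1\times\Delta^n$, because the terms of $K$ are projective over $X$. The part of this image lying over $Y$ maps quasi-finitely into $(\Gamma_\alpha)_\pi$. So the image is admissible, as required.
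\end{proof}

\section{The main theorem}

We first prove Theorem \ref{thmB}, with the parameters needed for Bass's construction.

\begin{thm}\label{basechange}
Let $X$ be smooth and affine, $Y\subset X$ closed with $\dim Y\le j$, and $S=\A^a\times\G_m^b$. Then $E(X^h_Y(S))\to E(Y\times S)$ is an equivalence.
\end{thm}
\begin{proof}
We may assume that $Y$ is reduced. Put $F(S)=E(X^h_Y(S),Y)$. We must show that $F(S)=0$.

Take first $S=\Spec k$ and argue by induction on $\dim Y$, starting from $Y=\emptyset$. Consider a class in $F(k)$. After replacing $X$ by an \'etale neighbourhood of $Y$, it comes from a class $x$ in $E(X,Y)$. Choose $g\in\sO(X)$ such that $Y\setminus\{g=0\}$ is smooth and dense in $Y$, and put $Z=Y\cap\{g=0\}$. In the fibre sequence
$$E(X^h_Z,Y)\to E(X^h_Z,Z)\to E(Y\times_XX^h_Z,Z)$$
the middle term vanishes by induction, and the last one by Proposition \ref{proper}. So the first term vanishes. Hence $x$ dies in $E(X_1,Y)$ for some \'etale neighbourhood $X_1$ of $Z$.

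Thus $x$ lifts to $G(k)$, and by Proposition \ref{moving} it lifts to $C_*G^\qf(k)$. Pulling back to the tubes, we see that $G^\qf\to F$ factors as
$$G^\qf\longrightarrow\fib(D_X\to D_{X_1})\longrightarrow D_X\longrightarrow F.$$
By Proposition \ref{local}, the second term becomes zero after applying $C_*$ and evaluating on $k$. So $x$ dies in $C_*F(k)$, which is $F(k)$ by Lemma \ref{hi}. This proves that $F(k)=0$.

For general $S$, Lemma \ref{hi} lets us assume $a=0$. We use induction on $b$, for all fields $k$ at once. It suffices to show that
$$H^iF(\G_m\times S')\to H^iF(S'_{k(t)})$$
is injective, where $S'=\G_m^{b-1}$. This is a standard property of homotopy invariant presheaves with transfers, and we recall the proof. Let $U\subset\G_m$ be the complement of the zeros of a monic polynomial $q$ with $q(0)\ne0$. The polynomials
$$p_1=1+q(u)\Big(u^2-\frac{1+t}{q(0)}\Big),\qquad p_2=1+uq(u)$$
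are monic in $u$ and are units where $uq(u)=0$. So they define finite correspondences from $\G_m=\Spec k[t^{\pm1}]$ to $U$. The polynomial $\lambda p_1+(1-\lambda)(u-t)p_2$ is monic with constant term $-t$. It gives a homotopy from the identity of $\G_m$ to ${\rm div}(p_1)-{\rm div}(p_2)$, which factors through $U$. Hence restriction from $\G_m\times S'$ to $U\times S'$ is injective, and we pass to the limit over $U$.
\end{proof}

\begin{thm}\label{main}
Let $Y$ be an affine scheme of finite type over $k$. For all $j,r\ge0$ with $j+r\ge\dim Y$, the cycle map induces an equivalence
$$\beta^r\sZ^{j+r}(Y,\bullet)\ \simeq\ \Z(j)(Y)[2j].$$
The case $r=0$ is Theorem \ref{thmA}.
\end{thm}
\begin{proof}
Put $w=j+r$. By \eqref{bass}, it suffices to show that
$$\cl:\sZ^w(Y\times S,\bullet)\to\Z(w)(Y\times S)[2w]$$
is an equivalence for $S=\A^a\times\G_m^b$. Its cone vanishes after tensoring with $\Q$, by Proposition \ref{rational}.

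Modulo $\ell$, the source is the realization of the simplicial object $n\mapsto E^w((X^n)^h_Y(S))[2w]$. By Theorem \ref{basechange}, restriction identifies each term with $E^w(Y\times S)[2w]$. (If $X^n$ is not of finite type, it is a cofiltered limit of smooth affine schemes containing $Y$ as a closed subscheme, and we pass to the limit.) So the simplicial object is constant, and the cone of $\cl$ vanishes modulo every $\ell$. Hence it is zero.
\end{proof}

\begin{cor}
Let $Y$ be separated and of finite type over $k$, with a finite affine open covering $\mathfrak U$. Use the standard resolutions of Remarks \ref{rmks}(ii). If $j+r\ge\dim Y$, then for all $n\in\Z$
$$H_n\big(\check C(\mathfrak U,\beta^r\sZ^{j+r})\big)\cong H^{2j-n}(Y,\Z(j)).$$
In particular, these groups of cycles form the $E_2$ term of a spectral sequence converging to the non-connective $K$-theory of $Y$.
\end{cor}
\begin{proof}
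Apply Theorem \ref{main}, Zariski descent, and \cite[Theorem 1.1(1)]{EM}.
\end{proof}

\begin{cor}
Let $Y$ be of finite type over $k$, of dimension $d$.
\begin{itemize}
\item[(i)] If $\sO$ is a local ring of $Y$, then $H^i(\sO,\Z(j))=0$ for $i>j\ge\dim\sO$.
\item[(ii)] Let $j\ge d$, and let $\epsilon$ be the map from the \'etale site to the Zariski site. Then
\begin{gather*}
\Z(j)(Y)/\ell\simeq R\Gamma_{Zar}(Y,\tau^{\le j}R\epsilon_*\mu_\ell^{\otimes j}),\\
H^{j+d}(Y,\Z(j))\cong H^d_{Zar}(Y,\sK^M_j)\cong H^d_{Nis}(Y,\sK^M_j).
\end{gather*}
\item[(iii)] If $Y$ is affine, $H^{2d}(Y,\Z(d))$ is Fulton's group $\colim_{Y\to T}CH^d(T)$, where $T$ runs over smooth affine $k$-schemes.
\end{itemize}
\end{cor}
\begin{proof}
(i) Lifting a transcendence basis of the residue field, we may view $\sO$ as a local ring of a scheme of dimension $\dim\sO$ over a larger field. By Theorem \ref{main}, Lemma \ref{lke} and passage to the limit, $\Z(j)(\sO)$ is the lisse motivic cohomology of $\sO$. For a local ring this lies in degrees $\le j$ \cite[Theorem 1.10]{EM}.

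(ii) By (i), the Zariski and Nisnevich cohomology sheaves of $\Z(j)$ on $Y$ vanish in degrees $>j$. The sheaf in degree $j$ is $\sK^M_j$ \cite[Theorem 1.9]{EM}. In degrees $\le j$, $\Z(j)/\ell$ agrees with \'etale cohomology \cite[Theorem 1.1(3)]{EM}. Both formulas follow, since the two sites have cohomological dimension at most $d$.

(iii) The complexes $\Z(d)(T)$ in Lemma \ref{lke} lie in degrees $\le2d$, so $H^{2d}$ commutes with the colimit.
\end{proof}

\begin{rmk}\label{sharp}
For every $j<d$, Theorem \ref{thmA} fails for some $Y$ of dimension $d$. Take $k=\Q$ and let $Y$ be the union of the proper faces of $\Delta^{d+1}$. By (M3) and descent for this closed covering, $H^{j+d}(Y,\Z/2(j))$ contains $K^M_j(\Q)/2\ne0$. But $j+d>2j$, and $\sZ^j(Y,\bullet)/2$ has no homology in negative degrees. The same example shows that the bound in Theorem \ref{thmB} is sharp.
\end{rmk}

\begin{chal}
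Two questions are left open. The first is whether Theorem \ref{thmA} holds in characteristic $p$. Even granting resolution of singularities, the proof of Lemma \ref{hi} does not apply to $p$-torsion coefficients, and these carry the additive part of the theory. The second is whether the \v Cech complex can be removed. If $Y$ is projective and $j\ge\dim Y$, is $\Z(j)(Y)$ the homotopy colimit of the $\Z(j)(T)$ over all maps from $Y$ to smooth quasi-projective varieties $T$?
\end{chal}

\end{document}
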